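\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathcal P}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dive}{\operatorname{div}}

\title{Neumann heat flow and gradient flow for the entropy\\ on H\"older domains: the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Neumann heat flow is a Wasserstein gradient flow for the Boltzmann entropy on every bounded $C^{0,\alpha}$-domain in $\R^n$ if and only if $\alpha\ge\frac{2n-4}{3n-4}$. No bound on the curvature of the boundary is needed. Below this exponent there are domains, and bounded positive initial densities, for which the entropy has no gradient flow.
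\end{abstract}

\section{Introduction}

Let $n\ge2$ and $0<\alpha\le1$. In all that follows, $\Omega\subset\R^n$ is a bounded connected open set of class $C^{0,\alpha}$. This means that each boundary point lies in a \emph{chart} $(Z,g)$: an open set $Z$ and a function $g\in C^{0,\alpha}(\R^{n-1})$ such that, in suitable orthonormal coordinates $x=(x',x_n)$,
\[ \Omega\cap Z=\{x_n<g(x')\}\cap Z. \]
We equip $Y=\overline\Omega$ with its length metric $d_Y$ and with Lebesgue measure $m$, and write $W$ for the $L^2$-Wasserstein distance of $d_Y$. The \emph{Boltzmann entropy} is $\Ent(\rho m)=\int\rho\log\rho\,dm$, with value $+\infty$ on measures without density. The \emph{Cheeger energy} of $(Y,d_Y,m)$ is denoted by $\Ch_Y$.

Jordan, Kinderlehrer and Otto \cite{JKO} discovered that the heat flow on $\R^n$ is the gradient flow for the entropy. Ambrosio, Gigli and Savar\'e \cite{AGS14} extended this to CD$(K,\infty)$-spaces, and thereby to convex domains. Lierl and Sturm \cite{LS} treated non-convex sets, namely the regularly $\kappa$-convex subsets of RCD$^*(K,N)$-spaces. For smooth sets, their condition amounts to a lower bound on the second fundamental form. Casteras, Flaim and Monsaingeon \cite{CFM} proved a chain rule for the entropy on smooth non-convex domains, using Sturm's gradient estimate \cite{St}.

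All these arguments rest on curvature bounds. A H\"older domain has none. It may have re-entrant corners, cusps and infinitely many thin teeth, so that $m$ need not even be doubling on $(Y,d_Y)$. Our main result is that the two flows agree nevertheless, down to and including the exponent
\[ \alpha_n:=\frac{2n-4}{3n-4}. \]
Thus $\alpha_2=0$, $\alpha_3=\frac25$, $\alpha_4=\frac12$, and $\alpha_n<\frac23$ for all $n$. As in \cite{LS}, gradient flows for the entropy are meant in the EDE-sense, with the true descending slope (Definition \ref{def}).

\begin{theorem}\label{main}
Assume $\alpha\ge\alpha_n$, and let $f_0\in L^2(Y,m)$ be a probability density. For a curve $(f_t)_{t\ge0}$ starting at $f_0$, the following are equivalent:
\begin{enumerate}
\item[(i)] $t\mapsto f_t$ is the gradient flow for $\Ch_Y$ in $L^2(Y,m)$;
\item[(ii)] $t\mapsto f_tm$ is a gradient flow for $\Ent$ in $(\P(Y),W)$, and $f$ is bounded on $[a,b]\times Y$ whenever $0<a<b<\infty$.
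\end{enumerate}
The boundedness requirement in (ii) can be omitted if
\begin{equation}\tag{U}\label{U}
n=2,\quad\text{or}\quad\partial\Omega\text{ is Lipschitz outside a compact set of zero capacity.}
\end{equation}
\end{theorem}

In particular, the equivalence of \cite[Theorem 1.1]{LS} holds without any side condition on every planar H\"older domain. The second main result shows that the range of $\alpha$ is optimal.

\begin{theorem}\label{counter}
Let $n\ge3$ and $0<\alpha<\alpha_n$. There are a bounded $C^{0,\alpha}$-domain $\Omega\subset\R^n$ and a probability density $f_0$, bounded above and away from zero, such that the heat flow $(f_t)$ satisfies
\[ |D^-\Ent|(f_tm)=\infty\qquad\text{for all }t\ge0. \]
No gradient flow for $\Ent$ starts at $f_0m$.
\end{theorem}

Two limitations should be stated. The ambient space here is Euclidean, so subsets of general RCD-spaces are not covered. Moreover, when \eqref{U} fails, we prove uniqueness of the gradient flow only among curves with locally bounded densities. We do not know whether this restriction is necessary.

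In place of convexity we use that $\Omega$ can locally be translated into itself. Section 2 derives from this a Rellich inequality and a weak $L^3$-estimate for the vertical derivative. The first follows the translation method of Savar\'e \cite{Sa}. The second is what allows us to reach $\alpha=\alpha_n$. In Section 3 we identify the slope of the entropy along the heat flow with the Fisher information. Section 4 completes the proof of Theorem \ref{main}, and Section 5 proves Theorem \ref{counter}.

\subsection{Some preliminaries}

\subsubsection*{Slopes and gradient flows}

\begin{definition}\label{def}
The \emph{descending slope} at a measure $\mu$ of finite entropy is
\[ |D^-\Ent|(\mu)=\limsup_{\nu\to\mu}\frac{[\Ent(\mu)-\Ent(\nu)]_+}{W(\mu,\nu)}. \]
A \emph{gradient flow} for $\Ent$ is a locally absolutely continuous curve $(\mu_t)_{t\ge0}$ of measures of finite entropy such that
\[ \Ent(\mu_0)=\Ent(\mu_t)+\frac12\int_0^t\big(|\dot\mu_r|^2+|D^-\Ent|^2(\mu_r)\big)\,dr\qquad\text{for all }t\ge0. \]
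\end{definition}

We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The constants may depend on the domain and on functions that have been fixed, but not on the running parameters.

\subsubsection*{The heat flow on $Y$}

Two nearby points of $Y$ can be joined by moving down, across and up in a chart. Hence $d_Y(x,y)\lesssim|x-y|^\alpha$, and $(Y,d_Y)$ is a compact geodesic space. Since $\partial\Omega$ is continuous, $m(\partial\Omega)=0$ and restrictions of functions in $C^\infty(\R^n)$ are dense in $H^1(\Omega)$ \cite{Ma}. Conversely, $d_Y$-Lipschitz functions are locally Lipschitz in $\Omega$. Therefore $\Ch_Y(f)=\frac12\int_\Omega|\nabla f|^2dm$ with domain $H^1(\Omega)$. Its gradient flow is $f_t=P_tf_0$, where $P_t=e^{t\Delta}$ and $\Delta$ is the Neumann Laplacian.

The \emph{Fisher information} is $F(\rho)=4\int_\Omega|\nabla\sqrt\rho|^2dm$ if $\sqrt\rho\in H^1(\Omega)$, and $+\infty$ otherwise. It is convex. We use two facts that hold on every compact metric measure space \cite[Theorem 7.4, Proposition 4.22, Lemma 6.1]{AGS14}. First,
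\begin{equation}\label{Fslope}
F(\rho)\le|D^-\Ent|^2(\rho m)\qquad\text{if }\Ent(\rho m)<\infty.
\end{equation}
Second, for every probability density $f_0\in L^2$ the curve $\mu_t=f_tm$, $f_t=P_tf_0$, is absolutely continuous, with
\begin{equation}\label{kuwada}
|\dot\mu_t|^2\le F(f_t)\ \text{ for a.e. }t,\qquad \Ent(\mu_0)=\Ent(\mu_t)+\int_0^tF(f_r)\,dr.
\end{equation}

Call $u\in\Dom(\Delta)$ \emph{admissible} if $u$ and $\Delta u$ are bounded. Such a function is $C^1$ in $\Omega$.

\begin{lemma}\label{smooth}
If $f_0\in L^2$ is a probability density and $t>0$, then $f_t$ is admissible and bounded away from zero. Its upper bound is uniform for $t\ge a>0$.
\end{lemma}

\begin{proof}
On a H\"older domain, $H^1(\Omega)\subset L^q(\Omega)$ for some $q>2$, and consequently $P_t:L^1\to L^\infty$ is bounded for $t>0$; see \cite{BD}. So $f_t$ and $\Delta f_t=P_{t/2}\Delta f_{t/2}$ are bounded. Choose a compact set $Y'\subset\Omega$ with $\|P_t\|_{1\to\infty}\,m(\Omega\setminus Y')\le\frac12$. Then $P_t1_{Y'}\ge\frac12$. By the strong maximum principle, $f_{2t}\ge\frac12\min_{Y'}f_t>0$.
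\end{proof}

\section{Vertical regularity}

The aim of this section is Proposition \ref{L3}. We fix a chart $(Z,g)$ and put $e=e_n$,
\[ h(x)=g(x')-x_n,\qquad D=\{h>0\},\qquad L_s=\{0<h<s\},\qquad T_s\psi(x)=\psi(x-se). \]
We call $h$ the \emph{depth}. For $s\ge0$, the operator $T_s$ is a contraction on each $L^p(D)$ and commutes with $\nabla$. Only the continuity of $g$ matters in this section.

\subsection{A Rellich inequality}

Fix $\chi\in C_c^\infty(Z)$. For $a,b\in\Dom(\Delta)$ put $A=\chi a$ and $B=\chi b$, regarded as elements of $H^1(D)$. Let $\|a\|$ be the norm in $H^1(\Omega)$. Define
\begin{align*}
R_s(a,b)&=\frac1s\int_D\nabla(A-T_sA)\cdot\nabla(B-T_sB)\,dm+\frac1s\int_{L_s}\nabla A\cdot\nabla B\,dm,\\
J_s(a,b)&=-\frac1s\int_0^s\!\!\int_D\chi\,\Delta a\;T_r\partial_nB\,dm\,dr,
\end{align*}
and $R(a)=\sup_{s>0}R_s(a,a)$. Each $R_s$ is a nonnegative symmetric form.

\begin{lemma}\label{rellich}
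For $a,b\in\Dom(\Delta)$ and $s>0$,
\[ |R_s(a,b)-J_s(a,b)-J_s(b,a)|\lesssim\|a\|\|b\|+\|a\|R_s(b,b)^{1/2}+\|b\|R_s(a,a)^{1/2}. \]
In particular, $R(a)\lesssim\|a\|^2+\sup_s|J_s(a,a)|<\infty$.
\end{lemma}

\begin{proof}
Since $\int_DT_s\psi=\int_D\psi-\int_{L_s}\psi$, we have
\[ sR_s(a,b)=\int_D\nabla A\cdot\nabla(B-T_sB)+\int_D\nabla B\cdot\nabla(A-T_sA). \]
Put $\psi=B-T_sB=\int_0^sT_r\partial_nB\,dr$ and $X=a\nabla\chi$. Testing the equation for $a$ with $\chi\psi$ gives
\[ \int_D\nabla A\cdot\nabla\psi=sJ_s(a,b)-\int_D\psi\,\nabla a\cdot\nabla\chi+\int_DX\cdot\nabla\psi. \]
The middle term is $O(s\|a\|\|b\|)$. The last term equals
\[ \int_{L_s}X\cdot\nabla B+\int_D(T_sX-X)\cdot T_s\nabla B. \]
Here the second integral is again $O(s\|a\|\|b\|)$. For the first, the Sobolev inequality on vertical half-lines gives $\int_{L_s}|X|^2\lesssim s\|a\|^2$, while $\int_{L_s}|\nabla B|^2\le sR_s(b,b)$. This proves the estimate. The last assertion follows by taking $b=a$ and using Young's inequality.
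\end{proof}

\subsection{A weak $L^3$-estimate}

\begin{proposition}\label{L3}
If $u$ is admissible and $Z'\subset Z$ is compact, then
\[ \lim_{\lambda\to\infty}\lambda^3\,m\big(\{x\in Z'\cap\Omega:|\partial_nu|>\lambda\}\big)=0. \]
\end{proposition}

\begin{proof}
Take $\chi=1$ near $Z'$ and suppose that the claim fails. Then there are $c>0$, numbers $\lambda_j\ge1$ with $\lambda_{j+1}\ge2\lambda_j$, and sets $S_j\subset Z'\cap\{|\partial_nu|>\lambda_j\}$ with $m(S_j)=c\lambda_j^{-3}$. For $N\in\mathbb N$ put
\[ w=\operatorname{sign}(\partial_nu)\sum_{j=1}^N\lambda_j^21_{S_j},\qquad a=(1-\Delta)^{-1}w. \]
The constants below do not depend on $N$.

The growth of $\lambda_j$ gives $|w|\le2|\nabla u|^2$. Let $C_0=\|u\|_\infty^2+2\|u\Delta u\|_\infty$ and $b=C_0-u^2$. For bounded $\psi\ge0$ in $H^1(\Omega)$,
\[ \int\nabla b\cdot\nabla\psi+\int b\psi=\int\big(2|\nabla u|^2+2u\Delta u+b\big)\psi\ge\int|w|\psi. \]
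The choice $\psi=(\pm a-b)_+$ shows that $|a|\le C_0$. Hence also $\|a\|^2=\int wa\lesssim1$.

Next we bound $R(a)$. For $\sigma>0$ write
\[ \partial_nA=\frac{A-T_\sigma A}\sigma+\frac1\sigma\int_0^\sigma(\partial_nA-T_r\partial_nA)\,dr. \]
The first term is $O(1/\sigma)$ in $L^\infty(D)$. The second has norm at most $(\sigma R(a))^{1/2}$ in $L^2(D)$. With $\sigma=\varepsilon/\lambda_j$ we obtain, for every $r\ge0$,
\[ \lambda_j^2\int_{S_j}|T_r\partial_nA|\,dm\lesssim\varepsilon^{-1}+(\varepsilon R(a))^{1/2}. \]
Since $-\Delta a=w-a$, Lemma \ref{rellich} yields $R(a)\lesssim1+N/\varepsilon+N(\varepsilon R(a))^{1/2}$. We know that $R(a)$ is finite, so the choice $\varepsilon=N^{-1/2}$ gives $R(a)\lesssim N^{3/2}$.

On the other hand, $|J_s(u,a)|\lesssim1$, and
\[ \lim_{s\to0}J_s(a,u)=\int\chi(w-a)\,\partial_n(\chi u)\,dm\ge cN-C. \]
Lemma \ref{rellich} and the inequality $|R_s(a,u)|^2\le R(a)R(u)$ now give $cN\lesssim1+R(a)^{1/2}\lesssim N^{3/4}$. This is false for large $N$.
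\end{proof}

\section{Controlling the slope}

We now prove the inequality opposite to \eqref{Fslope} for the densities that occur along the heat flow.

\begin{theorem}\label{slope}
Assume $\alpha\ge\alpha_n$. If $u$ is an admissible probability density, bounded away from zero, then $|D^-\Ent|^2(um)=F(u)$.
\end{theorem}

Fix such a $u$. Decreasing $\alpha$, we may assume that $\alpha=\alpha_n$ if $n\ge3$. Put $\beta=1/\alpha$. For $n\ge3$ we then have
\begin{equation}\label{beta}
\beta(n-2)-1=\tfrac32(n-2).
\end{equation}

\subsection{A dual bound}

For $\tau>0$ and continuous functions $\varphi$ and $v>0$ on $Y$, put
\[ H_\tau\varphi(x)=\sup_{y\in Y}\Big(|\varphi(x)-\varphi(y)|-\frac{d_Y^2(x,y)}{2\tau}\Big),\qquad
G_\tau(v)=\int\Big(\frac{(u-v)^2}v+u\,H_\tau(\log v)\Big)dm. \]
The first expression is a variant of the Hopf--Lax formula, whose role in this context goes back to \cite{AGS14}.

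\begin{lemma}\label{dual}
If $\limsup_{\tau\to0}\tau^{-1}\inf_vG_\tau(v)\le\frac12F(u)$, then $|D^-\Ent|^2(um)\le F(u)$.
\end{lemma}

\begin{proof}
Let $\mu=um$ and $\nu=\rho m$. The elementary inequalities
\[ \rho\log\rho\ge\rho\log v+\rho-v,\qquad u\log u\le u\log v+u-v+\frac{(u-v)^2}v \]
and an optimal coupling give
\[ \Ent(\mu)-\Ent(\nu)\le\int\frac{(u-v)^2}v\,dm+\int\log v\,d(\mu-\nu)\le G_\tau(v)+\frac{W^2(\mu,\nu)}{2\tau}. \]
With $\tau=W(\mu,\nu)/L$ we obtain $|D^-\Ent|(\mu)\le F(u)/(2L)+L/2$ for every $L>0$. Now minimize over $L$.
\end{proof}

\subsection{Approximation in a chart}

In the notation of Section 2, let $U=\chi u$ and
\[ V_s=\int_1^2\big(2T_{\theta s}U-T_{2\theta s}U\big)\,d\theta. \]
Thus $V_s=\int k_s(r)T_rU\,dr$, where $k_s$ has integral one, is supported in $[s,4s]$ and satisfies $|k_s|\lesssim1/s$. The function $V_s$ is $C^1$ on $\{h>-s\}$ and bounded uniformly in $s$. For small $s$ it vanishes outside a fixed compact subset of $Z$, so we may regard it as a function on $Y$.

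\begin{lemma}\label{approx}
We have $\int_D|V_s-U|^2dm\lesssim s^3$. For each $\delta>0$, the set $\{x\in D:|V_s-U|>\delta\}$ has measure $o(s^3)$ as $s\to0$.
\end{lemma}

\begin{proof}
The function $U-V_s$ is an average of the functions $(1-T_r)^2U$ with $s\le r\le2s$, and
\[ \|(1-T_r)^2U\|_2\le r\,\|\partial_n(1-T_r)U\|_2\le r^{3/2}R(u)^{1/2}. \]
For the second claim, put $\lambda=\delta/(24s)$ and $\psi=|\partial_nU|\,1_{\{|\partial_nU|>\lambda\}}$. Then
\[ |V_s-U|\le3\int_0^{4s}T_r|\partial_nU|\,dr\le\frac\delta2+3\int_0^{4s}T_r\psi\,dr. \]
Proposition \ref{L3} gives $\|\psi\|_1=o(\lambda^{-2})$, and Markov's inequality finishes the proof.
\end{proof}

The next lemma is a one-sided version, at small scales, of Haj\l asz's pointwise inequality \cite{Ha}. It is the place where the H\"older exponent enters.

\begin{lemma}\label{pointwise}
For small $s$ and $0<\ell\le s/8$ there are functions $q_s,E_{s,\ell}\ge0$ on $Y$ such that
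\[ |V_s(x)-V_s(y)|\lesssim d_Y(x,y)\big(q_s(x)+E_{s,\ell}(x)^{1/2}\big)\qquad\text{if }d_Y(x,y)\le\ell. \]
The family $(q_s^2)_s$ is uniformly integrable, and
\[ \int E_{s,\ell}\,dm\lesssim\begin{cases}(\ell^2/s^3)^{(n-2)/2}&\text{if }n\ge3,\\ \ell^\alpha\log(1/s)&\text{if }n=2.\end{cases} \]
\end{lemma}

\begin{proof}
\emph{Step 1: the function $q_s$.} Let $\omega(t)=\kappa\min\{t,1\}^\beta$. Since $g$ is $\alpha$-H\"older, we can choose $\kappa>0$ so small that $|h-h(x)|\le h(x)/2$ on $B(x,2\omega(h(x)))$ for all $x\in D$. Put
\[ \Lambda(x)=\sup_{B(x,\omega(h(x)))}|\nabla U|. \]
Take $\tilde\chi\in C_c^\infty(Z)$ with $\tilde\chi=1$ near $\supp\chi$, and decrease $\kappa$ if necessary. As $\Delta u$ is bounded, the interior gradient estimate bounds $\Lambda^2(x)$ by a constant times one plus the mean of $|\nabla(\tilde\chi u)|^2$ over $B(x,2\omega(h(x)))$. Moreover, $\Lambda$ has bounded support. Fubini's theorem and Lemma \ref{rellich}, applied with $\tilde\chi$, give
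\begin{equation}\label{layer}
\Lambda\in L^2(D),\qquad\int_{L_t}\Lambda^2\,dm\lesssim t\quad\text{for all }t>0.
\end{equation}
For $p\in\R^n$ with $h(p)>-s/4$ define
\[ q_s(p)^2=\frac1s\int_{s/2}^{5s}\Lambda^2(p-re)\,dr,\qquad\varrho(p)=c\,\omega\big(h_+(p)+s\big), \]
with a small constant $c>0$. All points $p-re$ in this integral have depth $\approx h_+(p)+s$. The functions $q_s^2$ are averages of translates of $\Lambda^2\in L^1(D)$, so they are uniformly integrable on $D$.

If $h(p)\ge-s/8$, let $B_p$ be the \emph{horizontal} open ball with centre $p$ and radius $\varrho(p)$. For small $c$ we have $|h-h(p)|<(h_+(p)+s)/8$ on $B_p$, and $2\varrho(p)\le\omega(h(\tilde p)+r)$ for $\tilde p\in B_p$ and $r\ge s/2$. Hence $\varrho\approx\varrho(p)$ on $B_p$. The definitions of $V_s$ and $\Lambda$ then give
\begin{equation}\label{grad}
\sup_{B_p}|\nabla V_s(\cdot+\eta e)|\lesssim\inf_{B_p}q_s\qquad\text{for }|\eta|\le s/8.
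\end{equation}

\emph{Step 2: a chain of horizontal balls.} Let $d=d_Y(x,y)\le\ell$. We may assume that $x$ or $y$ lies in $\supp V_s$. A geodesic from $x$ to $y$ then stays in $Z$. Let $\gamma$ be its projection to the horizontal plane $\Pi$ through $x$, and let $\bar y$ be the endpoint of $\gamma$. This curve has length at most $d$, and $h\ge-s/8$ on it. Define $w(p)=V_s(p+(y_n-x_n)e)$ for $p\in\Pi$. Then $w(\bar y)=V_s(y)$, and \eqref{grad} gives $|V_s(x)-w(x)|\lesssim d\,q_s(x)$. If $\gamma\subset B_x$, it also gives $|w(x)-w(\bar y)|\lesssim d\,q_s(x)$.

Otherwise $\varrho(x)\le\diam\gamma$. It follows that $\varrho(p)\lesssim\diam\gamma\le d$ for all $p\in\gamma$, because $\varrho(p)>\diam\gamma$ implies $x\in B_p$. By Vitali's lemma, $\gamma$ is covered by finitely many balls $B_i=B_{p_i}$, with $p_i\in\gamma$ and radii $\varrho_i$, such that the concentric balls $\frac13B_i$ are disjoint. Each $\frac13B_i$ contains a part of $\gamma$ of length $\gtrsim\varrho_i$, so $\sum\varrho_i\lesssim d$. Since $\gamma$ is connected, \eqref{grad} and the Cauchy--Schwarz inequality give
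\[ |w(x)-w(\bar y)|\lesssim\sum_i\varrho_i\inf_{B_i}q_s\lesssim d^{1/2}\Big(\int_{\bigcup B_i}q_s^2\,\varrho^{2-n}\,dp'\Big)^{1/2}. \]
On $\bigcup B_i$ we have $|p-x|+\varrho(p)\le Cd$. The right-hand side is therefore $\lesssim d\,E_{s,\ell}(x)^{1/2}$, where
\[ E_{s,\ell}(x)=\int\frac{q_s(p)^2\,\varrho(p)^{2-n}}{|p-x|+\varrho(p)}\,dp' \]
and the integral runs over $p\in\Pi$ with $h(p)>-s/4$ and $|p-x|+\varrho(p)\le C\ell$. We extend $q_s$ and $E_{s,\ell}$ by zero from $Y\cap Z$ to $Y$.

\emph{Step 3: the integral of $E_{s,\ell}$.} Integrate first in $x'$. The kernel contributes a factor $\lesssim\ell^{n-2}$ if $n\ge3$, and $\lesssim\log(1/s)$ if $n=2$. The condition $\varrho(p)\le C\ell$ forces $h_+(p)+s\lesssim\ell^\alpha$. By Fubini's theorem, the remaining integral is at most a constant times
\[ \int_{\{s/4<h<C\ell^\alpha\}}\Lambda^2\,h^{-\beta(n-2)}\,dm. \]
For $n=2$ this is $\lesssim\ell^\alpha$ by \eqref{layer}. For $n\ge3$ we sum \eqref{layer} over dyadic layers and obtain $s^{1-\beta(n-2)}$, which equals $s^{-3(n-2)/2}$ by \eqref{beta}.
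\end{proof}

\subsection{Proof of Theorem \ref{slope}}

Choose a finite smooth partition of unity $\chi_0+\sum_i\chi_i=1$ on $Y$, with $\chi_0\in C_c^\infty(\Omega)$ and each $\chi_i$ supported in a chart. We add an index $i$ to the objects built from $\chi_i$. Fix $K\ge2$ and put
\[ s=(K\tau)^{1/3},\qquad\sigma=(\tau/K)^{1/3},\qquad\delta=K^{-2}. \]
The scale $s$ is good for Lemma \ref{pointwise}, and the scale $\sigma$ is good for Lemma \ref{approx}. We combine the two. Let $[\cdot]_\delta$ denote truncation to $[-\delta,\delta]$, and let $v$ be the truncation of
\[ \chi_0u+\sum_i\big(V^i_s+[V^i_\sigma-V^i_s]_\delta\big) \]
to the interval $[\frac12\inf u,\,2\sup u]$. Put $\varphi=\log v$. The constants below are independent of $K$. The symbol $o(\cdot)$ refers to $\tau\to0$ with $K$ fixed.

The $i$-th summand equals $V^i_\sigma$ except where $|V^i_\sigma-V^i_s|>\delta$. Lemma \ref{approx} therefore gives
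\begin{equation}\label{err}
\int\frac{(u-v)^2}v\,dm\lesssim\frac\tau K+o(\tau).
\end{equation}

Since $\varphi$ is uniformly bounded, only points with $d=d_Y(x,y)\le\ell:=C\sqrt\tau$ matter in the supremum defining $H_\tau\varphi(x)$. We have
\[ |\varphi(x)-\varphi(y)|\lesssim d+\sum_i\Big(|V^i_s(x)-V^i_s(y)|+\min\big\{\delta,|V^i_\sigma(x)-V^i_\sigma(y)|\big\}\Big). \]
If $d>\ell':=C'\sqrt{\delta\tau}$ with $C'$ large, the minima contribute at most $d^2/(4\tau)$ in total. Also $\ell,\ell'\le\sigma/8$ for small $\tau$. Lemma \ref{pointwise} and Young's inequality thus yield
\[ \tau^{-1}H_\tau\varphi\lesssim1+\sum_i\big((q_s^i)^2+(q_\sigma^i)^2+E^i_{s,\ell}+E^i_{\sigma,\ell'}\big). \]
Both $\ell^2/s^3$ and $\ell'^2/\sigma^3$ are $\lesssim1/K$. So the $E$-terms have integral $\lesssim K^{-(n-2)/2}\le K^{-1/2}$ if $n\ge3$, and integral $o(1)$ if $n=2$. The other terms are uniformly integrable. Given $\varepsilon>0$, there is therefore a compact set $Y'\subset\Omega$ such that
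\begin{equation}\label{outer}
\limsup_{\tau\to0}\frac1\tau\int_{Y\setminus Y'}u\,H_\tau\varphi\,dm\le\varepsilon+CK^{-1/2}.
\end{equation}

Near $Y'$ we have $V^i_s,V^i_\sigma\to\chi_iu$ in $C^1$. Hence the truncations are eventually inactive there, and $\varphi\to\log u$ in $C^1$. As $d_Y(x,y)\ge|x-y|$, it follows that $\tau^{-1}H_\tau\varphi\le\frac12|\nabla\log u|^2+o(1)$ uniformly on $Y'$. Together with \eqref{err} and \eqref{outer}, this gives
\[ \limsup_{\tau\to0}\tau^{-1}\inf_vG_\tau(v)\le\tfrac12F(u)+\varepsilon+CK^{-1/2}. \]
Let $\varepsilon\to0$ and $K\to\infty$, and apply Lemma \ref{dual} and \eqref{Fslope}. \qed

\section{The heat flow as gradient flow for the entropy}

Theorem \ref{slope} will give existence of the gradient flow. For uniqueness we need a chain rule. In Sections 4.1 and 4.2 the exponent $\alpha\in(0,1]$ is arbitrary.

\subsection{A chain rule}

Recall that a compact set $N$ has zero capacity if there are Lipschitz functions $\eta_j:\R^n\to[0,1]$ that vanish near $N$ and satisfy $\eta_j\to1$ a.e.\ and $\int|\nabla\eta_j|^2\to0$. On the whole space, the approximation result behind the next lemma is known from work on Markov uniqueness \cite{RZ,CF}.

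\begin{lemma}\label{parts}
Let $0\le f\in H^1(\Omega)$, and let $\varphi\in H^1(\Omega)\cap L^\infty$ vanish on $\{f\ge M\}$ for some $M$. Let $J$ be a vector field on $\R^n$, zero outside $\Omega$, with $\int_\Omega|J|^2/f^2<\infty$ and $\dive J\in L^1(\R^n)$. If $f$ is bounded or \eqref{U} holds, then
\[ \int_\Omega J\cdot\nabla\varphi\,dm=-\int_\Omega\varphi\,\dive J\,dm. \]
\end{lemma}

\begin{proof}
Since $J\in L^1$, the identity holds for functions that are locally Lipschitz near $Y$. By weak compactness it extends to every a.e.\ limit of uniformly bounded functions $w_s$ of this kind for which $\int_\Omega|\nabla w_s|^2(1+f^2)$ stays bounded. For bounded $f$, the claim thus follows from the density of smooth functions in $H^1(\Omega)$ and truncation.

Next let $w=\chi\varphi$, where $\chi$ is supported in a chart and either $g$ is Lipschitz or $n=2$. Interior balls count as charts with constant $g$. Multiplying $f$ by a cut-off that equals one near $\supp\chi$, we may assume $f\in H^1(D)$. We construct approximations $w_s$ and monotone, positively homogeneous averages $\langle\cdot\rangle=\langle\cdot\rangle_{x,s}$ with the following property. For all constants $c$, all $\psi\in H^1(D)$ and a.e.\ $x\in D$,
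\begin{equation}\label{avg}
|w_s(x)-c|+s|\nabla w_s(x)|\lesssim\langle|w-c|\rangle,\qquad\langle|\psi-\psi(x)|\rangle\lesssim s\,G_\psi(x),
\end{equation}
where $G_\psi\in L^2(D)$ does not depend on $s$.

If $g$ is Lipschitz, let $\langle\cdot\rangle$ be the mean over $B(x-Cse,s)$ with $C$ large, and let $w_s(x)$ be a smooth average of $w$ over this ball. The segments from $x$ to the ball lie in $D$. So \eqref{avg} holds with $G_\psi$ the maximal function of $|\nabla\psi|1_D$.

If $n=2$ and $p\in D$, intersect $D$ with the horizontal segment of length $2s$ centred at $p$, and let $I(p)$ be the component containing $p$. Let $\bar w(p)$ be the mean of $w$ over $I(p)$. Either $I(p)$ has length at least $s$, or it is locally independent of $p_1$. Hence $|\partial_1\bar w(p)|\lesssim s^{-1}\operatorname{osc}_{I(p)}w$. Take a smooth probability density $k$ supported in $(1,2)$, and put
\[ w_s(x)=\int_1^2k(\theta)\,\bar w(x-\theta se)\,d\theta,\qquad\langle\psi\rangle=\int_1^2\operatorname*{ess\,sup}_{I(x-\theta se)}\psi\;d\theta. \]
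Then $w_s$ is locally Lipschitz on $\{h>-s\}$, and the first estimate in \eqref{avg} holds. For the second, move first down and then sideways. This gives $G_\psi=M_2(\partial_2\psi)+M_2M_1(\partial_1\psi)$, where $M_j$ is the one-dimensional maximal operator in direction $j$, applied to extensions by zero.

In both cases, \eqref{avg} with $c=w(x)$ shows that $w_s\to w$ a.e.\ and $|\nabla w_s|\lesssim G_w$. Since $w=0$ on $\{f\ge M\}$, we also have
\[ (f(x)-M)_+\,|w|\le\|w\|_\infty\,|f(x)-f|. \]
So \eqref{avg} with $c=0$ gives $(f-M)_+|\nabla w_s|\lesssim G_f$. The identity therefore holds for $w$.

A partition of unity now settles the case $n=2$. In the other case of \eqref{U}, it gives the identity for $\eta_j\varphi$. We may let $j\to\infty$ because $\varphi J\in L^2$.
\end{proof}

For smooth domains, a stronger form of the following proposition is proved in \cite{CFM} by regularizing in space and time. Here we regularize in time only.

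\begin{proposition}\label{chain}
Let $\mu_t=\rho_tm$, $t\in[t_0,t_1]$, be an absolutely continuous curve of measures of finite entropy, with $\int(|\dot\mu_t|^2+F(\rho_t))\,dt<\infty$. Assume that $\rho$ is bounded or that \eqref{U} holds. Then for a.e.\ $a<b$ in $(t_0,t_1)$,
\[ \Ent(\mu_a)-\Ent(\mu_b)\le\frac12\int_a^b\big(|\dot\mu_t|^2+F(\rho_t)\big)\,dt. \]
\end{proposition}

\begin{proof}
The metric $d_Y$ dominates the Euclidean metric. By \cite[Theorem 8.3.1]{AGS05} there is thus a vector field $J$ with $\partial_t\rho+\dive J=0$ on $\R^n$ and $\int|J_t|^2/\rho_t\le|\dot\mu_t|^2$ for a.e.\ $t$. Let $\rho^\varepsilon,J^\varepsilon$ be mollifications in time. Then $t\mapsto\rho_t^\varepsilon$ is $C^1$ with values in $L^1$, and $\dive J^\varepsilon_t=-\partial_t\rho^\varepsilon_t\in L^1$. By convexity, $F(\rho_t^\varepsilon)+\int|J_t^\varepsilon|^2/\rho_t^\varepsilon$ is bounded by the mollification of $F(\rho_t)+|\dot\mu_t|^2$.

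Let $e_M(0)=0$, and let $e_M'(r)$ be the truncation of $\log r$ to $[-M,M]$. Apply Lemma \ref{parts} with $f=\sqrt{\rho_t^\varepsilon}$ and $\varphi=e_M'(\rho_t^\varepsilon)-M$. As mass is conserved,
\[ -\frac d{dt}\int e_M(\rho_t^\varepsilon)\,dm=-\int J^\varepsilon_t\cdot\nabla\varphi\,dm\le\frac12\int\frac{|J_t^\varepsilon|^2}{\rho_t^\varepsilon}\,dm+\frac12F(\rho_t^\varepsilon). \]
Integrate between two Lebesgue points $a<b$ of $t\mapsto\rho_t\in L^1$. Since $e_M$ is Lipschitz, we may let $\varepsilon\to0$. Finally let $M\to\infty$, so that $e_M(r)\to r\log r-r$.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{unique}
Let $f_0\in L^2$ be a probability density, and let $\rho_tm$ be a gradient flow for $\Ent$ starting at $f_0m$. If \eqref{U} holds, or if $\rho$ is bounded on $[a,b]\times Y$ for all $0<a<b<\infty$, then $\rho_t=P_tf_0$ for all $t$.
\end{proposition}

\begin{proof}
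We use Gigli's convexity argument \cite{Gi}. Put $\rho^1_t=P_tf_0$, $\rho_t^2=\rho_t$ and $\mu^i_t=\rho^i_tm$. By \eqref{kuwada} for $i=1$ and by \eqref{Fslope} for $i=2$,
\[ \frac12\int_a^b\big(|\dot\mu^i_t|^2+F(\rho^i_t)\big)\,dt\le\Ent(\mu_a^i)-\Ent(\mu_b^i)\qquad\text{for }0\le a<b. \]
Let $\bar\mu_t=\frac12(\mu_t^1+\mu_t^2)$ and
\[ j(t)=\tfrac12\Ent(\mu_t^1)+\tfrac12\Ent(\mu_t^2)-\Ent(\bar\mu_t)\ge0. \]
Both $F$ and $W^2$ are convex. In view of Lemma \ref{smooth}, Proposition \ref{chain} applies to $\bar\mu$ and gives $j(b)\le j(a)$ for a.e.\ $0<a<b$. Moreover, $\Ent(\mu^i_a)\le\Ent(f_0m)$ and $\Ent$ is lower semicontinuous, so $j(a)\to0$ as $a\to0$. Hence $j=0$ a.e. Strict convexity of the entropy and continuity of the curves imply $\mu^1=\mu^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $f_t=P_tf_0$ and $\mu_t=f_tm$. By Lemma \ref{smooth} and Theorem \ref{slope}, $f$ is bounded for $t\ge a>0$, and $|D^-\Ent|^2(\mu_t)=F(f_t)$ for all $t>0$. By \eqref{kuwada} and the definition of the slope, for a.e.\ $t$,
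\[ F(f_t)=-\frac d{dt}\Ent(\mu_t)\le|D^-\Ent|(\mu_t)\,|\dot\mu_t|\le F(f_t). \]
Thus $|\dot\mu_t|^2=F(f_t)$ a.e., and \eqref{kuwada} becomes the equality in Definition \ref{def}. This proves (i) $\Rightarrow$ (ii). The converse and the last assertion follow from Proposition \ref{unique}. \qed

\section{Domains without a gradient flow}

This section proves Theorem \ref{counter}. As in the classical rooms-and-passages domains \cite{CH}, we use passages that are short but conduct almost no heat. They will join pillars, where the solution is comparatively large, to plates, where it is small. We place these structures along an edge at which the solution decays very slowly.

\subsection{The domain}

We write points as $(x,y,\xi,z)\in\R\times\R\times\R^{n-3}\times\R$, and put $x'=(x,y,\xi)$ and $R=|(x,y,z)|$. For $n=3$ the variable $\xi$ is absent.

\subsubsection*{Parameters}
The assumption $\alpha<\alpha_n$ says exactly that we can choose $\sigma$ with
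\[ \frac32<\sigma<\frac{2+(n-2)/\alpha}n. \]
Then $\sigma<1/\alpha$. For $r>0$ put
\[ K=r^{-\eta},\qquad\theta=K^{-2},\qquad H=Kr,\qquad w=H^{1/\alpha},\qquad\ell=r^\sigma. \]
Fix $\eta>0$ so small that $3\eta<2\sigma-3$ and that, for all small $r$,
\begin{equation}\label{par}
w\le\theta\ell,\qquad\ell\le\theta r,\qquad Hr^2w^{n-2}\ell^{-n}\le\theta r.
\end{equation}
This is possible because the three inequalities hold with strictly better exponents when $\eta=0$.

\subsubsection*{The cone}
For large $L$ let
\[ g_0(x,y)=-L\big(2\min\{|x|,|y|\}-\max\{|x|,|y|\}\big)_+,\qquad\mathcal C=\{z<g_0(x,y)\}\subset\R^3. \]
Note that $g_0=0$ on $\{2|x|\le|y|\}$ and on $\{2|y|\le|x|\}$. On the diagonals, $g_0=-L|x|$. Hence the relative boundary of
\[ \Sigma=\mathcal C\cap S^2\cap\{x>|y|,\ x>1/L\} \]
in $\mathcal C\cap S^2$ is contained in $\{x=1/L\}$. Let $\Phi\ge0$ be a first eigenfunction of the spherical Laplacian on $\Sigma$, with Dirichlet condition on $\{x=1/L\}$ and Neumann condition elsewhere. It is bounded, by Moser's iteration. Write its eigenvalue as $\gamma(\gamma+1)$ with $\gamma>0$. The test function $\log(Lx)/\log L$ shows that $\gamma\lesssim1/\log L$. We fix $L$ such that $\gamma<\eta/2$.

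\subsubsection*{The structure of size $r$}
Let $c=(c_x,c_y,c_\xi)$ run through the points of $(4\ell\mathbb Z)^{n-1}$ in
\[ [\tfrac52r,\tfrac72r]\times[\tfrac{39}2r,\tfrac{41}2r]\times[\tfrac13,\tfrac23]^{n-3}. \]
Their number is $\approx r^2\ell^{1-n}$. To each $c$ we attach the following subsets of $\R^{n-1}$:
\begin{itemize}
\item the \emph{pillar} $A_c=c+[0,\ell]^{n-1}$;
\item the \emph{plate} $P_c=[-4r,4r]\times[c_y+2\ell,\,c_y+(2+\theta)\ell]\times(c_\xi+[0,\ell]^{n-3})$, and its part $B_c=P_c\cap\{c_x\le x\le c_x+\ell\}$;
\item the \emph{bridge} $S_c$, which is the segment from $c+\ell e_y\in A_c$ to $c+2\ell e_y\in B_c$.
\end{itemize}
Any two plates are equal or disjoint. Let $E_r$ be the union of all these sets and of their mirror images under $x\mapsto-x$. Put
\[ g_r(x')=H\big(1-\dist(x',E_r)/w\big)_+. \]
Since $H=w^\alpha$, the $\alpha$-H\"older seminorm of $g_r$ is at most one.

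Let $r_j=100^{-j}r_0$, $j\ge1$, with $r_0$ small. The functions $g_{r_j}$ have disjoint supports, contained in $\{2|x|<y,\ \xi\in[\frac14,\frac34]^{n-3}\}$. So their sum also has seminorm at most one. Define
\[ \Omega=\Big\{|x|<2,\ |y|<2,\ \xi\in(0,1)^{n-3},\ -2L-2<z<g_0+\sum_jg_{r_j}\Big\}. \]
This is a $C^{0,\alpha}$-domain, symmetric under $x\mapsto-x$. Its boundary is Lipschitz outside the part of the edge $\{R=0\}$ with $\xi\in[\frac14,\frac34]^{n-3}$. That set has codimension three, so \eqref{U} holds.

\subsection{An eigenfunction}

The embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact. Let $u$ minimize the Rayleigh quotient among the functions that are odd in $x$. Then $-\Delta u=\lambda u$ with $\lambda>0$, and we may assume that $u\ge0$ on $\{x>0\}$. Since $P_1$ maps $L^2$ into $L^\infty$, we can normalize $\|u\|_\infty=\frac12$.

For $r=r_j$ put $\delta=r^\gamma$ and
\[ A=\bigcup_cA_c\times(r,H),\qquad B=\bigcup_cB_c\times(r,H). \]
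Then $m(A)\approx Kr^3$ and $m(B)=\theta\,m(A)$. Let $u_A$ and $u_B$ be the means of $u$ over these sets.

\begin{lemma}\label{gap}
For all large $j$ we have $u_A\gtrsim\delta$ and $u_B\lesssim r^{\eta/2}$. In particular, $u_B=o(\delta)$.
\end{lemma}

\begin{proof}
Let $\mathcal S=\{0<z<g_r\}$, and let $P$ be the union of the plates. Put
\[ \kappa(x')=\min\big\{1,\,(2-4\dist(x',P)/\ell)_+\big\}. \]
The set $\mathcal S$ lies over the $w$-neighbourhoods of the plates, the pillars and the bridges. On the first of these, $\kappa=1$, and its horizontal measure is $\lesssim\theta r^2$. On the second, $\kappa=0$, and its horizontal measure is $\lesssim r^2$. The part of $\mathcal S$ over the third has volume $\lesssim Hr^2w^{n-2}\ell^{2-n}$, which is at most $\theta r\ell^2$ by \eqref{par}.

\emph{Step 1: the plates.} Let $\psi=\kappa\min\{z/r,1\}$ on $\mathcal S$, and $\psi=0$ elsewhere. The preceding bounds give $\int(|\nabla\psi|^2+\psi^2)\lesssim\theta r$. Testing the equation with $\psi^2u$ yields $\int\psi^2|\nabla u|^2\lesssim\theta r$. Now $\psi=1$ on $P\times(r,H)$, and $u=0$ on $\{x=0\}$. Integration in the $x$-direction gives $\int_Bu^2\lesssim\theta r^3$. Hence $u_B\lesssim K^{-1/2}=r^{\eta/2}$.

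\emph{Step 2: slow decay at the edge.} On $\{x>0\}$, the function $u$ is a nonnegative supersolution of the Neumann problem, and $\partial\Omega$ is locally Lipschitz there. By the weak Harnack inequality, $u$ is bounded away from zero on $\Sigma\times(0,1)^{n-3}$. The cone over $\Sigma$ carries none of the structures, and $R^\gamma\Phi$ is harmonic in it with the boundary conditions of $\Phi$. Testing with $(c_0R^\gamma\Phi-u)_+$, for a small constant $c_0>0$, shows that $u\ge c_0R^\gamma\Phi$ in this cone for $R<1$ and all $\xi$.

Let $p_0=(3,20,0)$ and $p_\pm=(3,20,\pm1)$. Extend $u$ by even reflections in $\xi$. The mean value inequality, applied along a chain of balls in the connected set $\mathcal C\cap\{x>0\}$ dilated by $r$, gives
\begin{equation}\label{ball}
u\gtrsim\delta\qquad\text{on }B(rp_-,r/2)\times(0,1)^{n-3}.
\end{equation}

\emph{Step 3: the pillars.} Let $b_0:\R^3\to[0,1]$ equal one on the two balls $B(p_\pm,\frac12)$, vanish outside $B(p_0,3)$, and be continuous and harmonic in between. It is Lipschitz, even in $z$, and positive in $B(p_0,3)$. For $z\le0$ put
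\[ b=c_1\delta\,b_0\big((x,y,z)/r\big), \]
with $c_1>0$ so small that $b\le u$ on the set in \eqref{ball}. The support of $b$ lies below the flat part of $\partial\mathcal C$ and does not touch the structures of other sizes.

Write $b^0(x')=b(x',0)$, and extend $b$ to $\mathcal S\cap\{x>0\}$ by
\[ b=\kappa\,b^0\,(1-z/r)_++(1-\kappa)\Big(b^0(c)+\big(b^0-b^0(c)\big)(1-z/\ell)_+\Big). \]
Where $\kappa<1$, the point $c$ is the unique one with $\dist(x',A_c\cup S_c)<w$. Put $b=0$ on the rest of $\Omega$. Then $b\in H^1(\Omega)$, and $b=b^0(c)\gtrsim\delta$ on $A_c\times(r,H)$. In the three parts of $\mathcal S$, the gradient of $b$ is bounded as follows:
\[ \text{plates: }\ \frac{C\delta}r\,1_{\{z<r\}},\qquad\text{pillars: }\ \frac{C\delta}r\,1_{\{z<\ell\}},\qquad\text{bridges: }\ \frac{C\delta}\ell. \]
By \eqref{par}, $\int_{\mathcal S}|\nabla b|^2\lesssim\theta r\delta^2$.

Let $v=(b-u)_+$ on $\{x>0\}$, and $v=0$ elsewhere. This function vanishes where $b=0$ and on the set in \eqref{ball}. Hence $\int_{\{z<0\}}\nabla b\cdot\nabla v=0$. Also $\int\nabla u\cdot\nabla v=\lambda\int uv\ge0$. Therefore
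\[ \int|\nabla v|^2\le\int_{\mathcal S}\nabla b\cdot\nabla v,\qquad\text{and so}\qquad\int|\nabla v|^2\lesssim\theta r\delta^2. \]
As $v=0$ at height $z=-3r$, integration along vertical lines gives $\int_Av^2\lesssim H^2\theta r\delta^2=r^3\delta^2$. The mean of $v$ over $A$ is thus $\lesssim\delta K^{-1/2}$. Since $u\ge b-v$, we conclude that $u_A\gtrsim\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{counter}}

The densities $f_t=(1+e^{-\lambda t}u)/m(\Omega)$ form a heat flow, and they are bounded above and away from zero. Fix $t\ge0$ and put $\mu=f_tm$. Constants may now depend on $t$. For $r=r_j$ and $\varepsilon=c_2\delta$ with $c_2>0$ small, consider the probability measure
\[ \nu_j=\big(f_t+\varepsilon1_B-\varepsilon\theta1_A\big)m. \]
On $A\cup B$ we have $0\le u\le\frac12$, so $\log(1+e^{-\lambda t}u)\approx u$ there. Taylor's formula and Lemma \ref{gap} give, for large $j$,
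\[ \Ent(\mu)-\Ent(\nu_j)\ge\varepsilon\,m(B)\big(C^{-1}u_A-Cu_B-C\varepsilon\big)\gtrsim\delta^2m(B). \]
To transport $\mu$ to $\nu_j$, we move mass at each height $z\in(r,H)$ from $A_c$ to $B_c$ across the bridge $S_c$. These paths lie in $Y$ and have length $\lesssim\ell$. Hence $W^2(\mu,\nu_j)\lesssim\delta\,m(B)\,\ell^2\to0$, and
\[ \frac{[\Ent(\mu)-\Ent(\nu_j)]_+^2}{W^2(\mu,\nu_j)}\gtrsim\frac{\delta^3m(B)}{\ell^2}\approx r_j^{\,3\gamma+\eta+3-2\sigma}\longrightarrow\infty, \]
because $3\gamma+\eta<3\eta<2\sigma-3$. So $|D^-\Ent|(f_tm)=\infty$ for every $t\ge0$.

Since $\Omega$ satisfies \eqref{U}, Proposition \ref{unique} shows that a gradient flow starting at $f_0m$ would be the curve $(f_tm)$. This curve violates the equality in Definition \ref{def}. \qed

\end{document}
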